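\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\title{Sylvester--Gallai theorems over fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

This note has two aims. One is to carry the Sylvester--Gallai theorem, in its complex and robust forms, and Hirzebruch's inequality from characteristic $0$ to characteristic $p$. The other is to show that these theorems can fail only through inseparability, the phenomenon that Ellenberg and Hablicsek \cite{EH} found behind the failure of Bourgain's incidence conjecture. Here the inseparability can be put to use, and it leads to a bound of the right order for configurations of every size.

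Let $k$ be a field of characteristic $p>0$ and let $S$ be a set of $n$ points in a projective space over $k$. The \emph{rank} of $S$ is the dimension of the vector space it spans, so a plane has rank $3$. A line is \emph{special} if it contains at least three points of $S$. For $0<\delta\le 1$, we call $S$ a \emph{$\delta$-SG configuration} if every point of $S$ is joined by special lines to at least $\delta(n-1)$ of the others. When $\delta=1$ we say simply \emph{SG configuration}. The letters $C$ and $c$ denote positive absolute constants, and all implied constants are absolute.

\begin{thm}\label{th:main}
Let $S$ be a $\delta$-SG configuration of $n$ points over a field of characteristic $p$. Then
\[
\rank S\le \frac{C}{\delta}\left(1+\frac{\log(1+\delta n)}{\log(2+\delta p)}\right).
\]
In particular, the rank is $O(1/\delta)$ whenever $n\le p$, and every SG configuration has rank $O(1+\log_p n)$.
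\end{thm}

Over $\C$, an SG configuration lies in a plane, by a theorem of Kelly \cite{Kelly}. Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY} proved that a $\delta$-SG configuration has rank $O(1/\delta^2)$, and Dvir, Saraf and Wigderson \cite{DSW} obtained the sharp order $O(1/\delta)$. The last two results rest on the positivity of Hermitian forms. They pass to characteristic $p$ by reduction, but only when $p$ is at least exponentially large in $n$.

In characteristic $p$ a logarithm is unavoidable. Place $h$ copies of $\P^{r-1}(\F_p)$, with $r\ge2$, in independent subspaces. This is a $\delta$-SG configuration with $\delta=1/(2h)$, and its rank is
\[
hr\ge \frac1{2\delta}\bigl(1+\log_p(\delta n)\bigr).
\]
So Theorem~\ref{th:main} is sharp, up to the value of $C$, throughout the range $p\ge\delta^{-2}$.

Two upper bounds were available before. The bound $O(\delta^{-1}\log n)$ holds over every field, by the theory of two-query codes \cite{DS}. Over $\F_p$, Bhattacharyya, Dvir, Saraf and Shpilka \cite{BDSS} proved a bound of the shape $\mathrm{poly}(p/\delta)+O(\delta^{-1}\log_p n)$, which has the right order when $p$ and $\delta$ are fixed and $n$ is very large. Neither gives bounded rank for an SG configuration with $n=p$ points, or even with $n=p^{1/100}$ points. We know of no earlier result that does.

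The \emph{counting} theorems of incidence geometry have been transferred to characteristic $p$ by the polynomial method. This was done for lines in $3$-space in \cite{EH} and by Koll\'ar \cite{Kollar}, and recently for the Szemer\'edi--Trotter theorem by Lewko \cite{Lewko} and by Miao and Xie \cite{MX}. Those estimates allow a positive proportion of all pairs to lie on three-point lines, so they do not bear on the rank of an SG configuration. What is needed is an inequality with an exact constant, and our method supplies one.

\begin{thm}\label{th:hirz}
Let $S$ be a set of $n\le p$ points, of rank $d\ge3$, over a field of characteristic $p$. Suppose that, for each $j$, every subspace of rank $j$ contains at most $jn/d$ points of $S$. Let $t_r$ be the number of lines containing exactly $r$ points of $S$. Then
\[
\sum_{r\ge2} r\,t_r\ \ge\ \Bigl(1-\frac2d\Bigr)n^2+n-\frac{d^3-d}{6}\cdot\frac{n^2}{\lfloor p/n\rfloor^{2}}.
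\]
\end{thm}

Over $\C$ the inequality holds without its last term. For $d=3$ this is Langer's strengthening \cite{La03} of Hirzebruch's inequality \cite{Hirz}, and for general $d$ it is due to de Borbon and Panov \cite{dBP}. In characteristic $p$, Langer \cite{La16} has proved inequalities of this kind under the hypothesis that the configuration lifts modulo $p^2$. Theorem~\ref{th:hirz} assumes no lifting.

\begin{cor}\label{co:planar}
Let $S$ be a set of $n$ points over a field of characteristic $p$.
\begin{itemize}
\item If $S$ has rank $3$, no line contains more than $2n/3$ of its points, and $p\ge4n^2$, then
\[
t_2+\frac34t_3\ \ge\ n+\sum_{r\ge5}\frac{r(r-4)}4\,t_r.
\]
\item If $S$ is an SG configuration and $p\ge4n^{3/2}$, then $S$ lies in a plane.
\end{itemize}
\end{cor}

\begin{proof}
In the first case the last term of Theorem~\ref{th:hirz} is at most $1/4$. The other terms lie in $\frac13\mathbb{Z}$, so $\sum rt_r\ge n^2/3+n$. Combine this with $\sum r(r-1)t_r=n(n-1)$.

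In the second case, suppose $S$ is not planar. Intersecting with a suitable subspace, we may assume that its rank is $4$. Fix a plane, and a point of $S$ outside it. The lines from that point to the points of $S$ in the plane contain distinct further points outside the plane. So every plane contains fewer than $n/2$ points, and Theorem~\ref{th:hirz} applies. Since $\lfloor p/n\rfloor\ge3\sqrt n$, it gives $\sum rt_r\ge n^2/2-n/9$. But $t_2=0$, so $\sum rt_r\le\frac12\sum r(r-1)t_r=(n^2-n)/2$, a contradiction.
\end{proof}

For $d=3$ and $n=o(p)$, Theorem~\ref{th:hirz} says that $\sum rt_r\ge(\frac13-o(1))n^2$. This range cannot be enlarged. Indeed, for $p\ge5$ the set $\{0,1,2,3\}\times\F_p$ has $n=4p$ points and $\sum rt_r=4p^2+4p=n^2/4+n$.

The argument behind Theorem~\ref{th:main} also produces subspaces of higher dimension that contain no unexpected points.

\begin{thm}\label{th:flats}
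Let $S$ be a set of $n$ points over a field of characteristic $p$, and let $g$ be a positive integer. If
\[
\rank S\ge Cg\left(1+\frac{\log n}{\log(2+p/g)}\right),
\]
then there are $g$ independent points of $S$ whose span contains no other point of $S$.
\end{thm}

This threshold controls the rank of depth-three polynomial identities. Saxena and Seshadhri \cite{SS} bounded it by $O(g\log n)$ over every field, and conjectured the bound $O(g\log_p n)$ in characteristic $p$. Theorem~\ref{th:flats} proves their conjecture for $p\ge g^2$, with $\log_pn$ read as $1$ when $n<p$.

\begin{question}
Our bounds fall short in two places. Can $\delta p$ and $p/g$ be replaced by $p$ in Theorems~\ref{th:main} and~\ref{th:flats}? This would gain at most a factor of order $\log(2/\delta)$ or $\log(2g)$. And does the first part of Corollary~\ref{co:planar} hold for all $n\le cp$?
\end{question}

\begin{rem}
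The flexy surfaces of \cite{EH} are excluded there by hypothesis, and those which are not planes have degree at least $p$. Their role is played below by a rational map to a Grassmannian whose derivative vanishes. Such a map is constant or has degree at least $p$, and this gives Theorem~\ref{th:hirz}. For larger configurations the map cannot be excluded. Instead we take its $p$-th root, which shows that a projection from a few points of $S$ shrinks a large part of $S$ by a factor of about $p$. Repeating this gives Theorem~\ref{th:main}.

Several ingredients are borrowed. The sheaves below are Ziegler's sheaves of derivations of a multiarrangement \cite{Ziegler}, and the computation of their second Chern class is the local-to-global computation of Abe, Terao and Wakefield \cite{ATW}. Bogomolov's inequality is applied to weighted arrangements over $\C$ in \cite{dBP}. Differentiating a destabilizing subsheaf is a standard device; see \cite{La04}. Measuring progress by the merging of points under projection is familiar from the theory of two-query codes \cite{DS}.
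\end{rem}

\bigskip

We turn to the proofs, beginning with the sheaves that are used in all three theorems.

\bigskip

Ranks do not change under field extension, so we take $k$ to be algebraically closed. Let $V$ be a vector space of dimension $d\ge3$, and let $v_1,\dots,v_n$ be distinct points of $\P(V)$, each represented by a vector. They need not span $V$. Put $X=\P(V^*)$ and let $K$ be its function field. Each $v_i$ is a linear form on $V^*$ and defines a hyperplane $H_i$.

Let $m=(m_1,\dots,m_n)$ be a vector of nonnegative integers. We write $m(Y)=\sum_{i\in Y}m_i$ for a set $Y$ of indices, and $|m|$ for the sum of all the $m_i$. Define $E_m$ and $\mathcal C$ by the exact sequence
\begin{equation}\label{eq:seq}
0\longrightarrow E_m\longrightarrow V^*\otimes\OO_X\longrightarrow\bigoplus_i\OO_{m_iH_i}\longrightarrow\mathcal C\longrightarrow0,
\end{equation}
in which the middle map is $f\mapsto(\langle v_i,f\rangle)_i$. Thus $E_m$ consists of the $V^*$-valued functions $f$ for which $\langle v_i,f\rangle$ vanishes to order $m_i$ along $H_i$. The middle map is surjective at any point lying on at most one $H_i$. So $\mathcal C$ is supported in codimension at least two, and $E_m$ is torsion-free of rank $d$ and degree $-|m|$.

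We use two facts about torsion-free sheaves on $X$. The \emph{slope} of such a sheaf is its degree divided by its rank.
\begin{itemize}
\item Every torsion-free sheaf has a Harder--Narasimhan filtration, whose quotients are torsion-free and slope semistable, with strictly decreasing slopes. If all these slopes for $A$ exceed all those for $G$, then $\mathrm{Hom}(A,G)=0$. See \cite[\S1.6]{HL}.
\item A slope semistable torsion-free sheaf $G$ on $X$, of rank $r$ and slope $\mu$, satisfies Bogomolov's inequality $2\ch_2(G)\le r\mu^2$. Langer \cite[Theorem 3.2]{La04} proved this for strongly semistable sheaves. On projective space every semistable sheaf is strongly semistable, by Mehta and Ramanathan \cite[Theorem 2.1]{MR}.
\end{itemize}

Let $b_1\le\dots\le b_d$ be the negatives of the Harder--Narasimhan slopes of $E_m$, each repeated according to the rank of its quotient. We call them the \emph{exponents} of $m$. They are nonnegative, because $E_m$ is a subsheaf of a trivial bundle, and their sum is $|m|$.

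The first lemma says that special lines force the exponents to be large in mean square. In it, $\ell$ runs over the lines containing at least two of the points, and we identify $\ell$ with the set of their indices. A pair $i<j$ is \emph{covered} if the line through $v_i$ and $v_j$ contains some $v_h$ with $h<i$.

\begin{lem}\label{le:chern}
Suppose $m_1\ge\dots\ge m_n\ge1$. Then
\begin{align}
\sum_jb_j^2&\ge\sum_im_i^2+\sum_\ell\Bigl(\frac{m(\ell)^2}2-\sum_{i\in\ell}m_i^2\Bigr),\label{eq:exact}\\
\sum_jb_j^2&\ge\sum_{i<j\ \mathrm{covered}}m_im_j.\label{eq:covered}
\end{align}
\end{lem}

\begin{proof}
Let $\lambda_\ell$ be the length of $\mathcal C$ at the generic point of the codimension-two subspace $\bigcap_{i\in\ell}H_i$. Apply Bogomolov's inequality to each Harder--Narasimhan quotient and add. Since $\ch_2(\OO_{m_iH_i})=-m_i^2/2$, the sequence \eqref{eq:seq} gives
\begin{equation}\label{eq:bog}
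\sum_jb_j^2\ge2\ch_2(E_m)=\sum_im_i^2+2\sum_\ell\lambda_\ell.
\end{equation}

Fix $\ell$. Let $V_\ell\subset V$ be the corresponding two-dimensional subspace, and let $R=\mathrm{Sym}\,V_\ell$, a polynomial ring in two variables. Only the $H_i$ with $i\in\ell$ pass through the generic point in question, and there the middle map of \eqref{eq:seq} factors through $V_\ell^*\otimes\OO_X$. Hence $\lambda_\ell$ is the length of the cokernel of
\[
V_\ell^*\otimes R\longrightarrow\bigoplus_{i\in\ell}R/(v_i^{m_i}).
\]
The kernel of this map is a graded second syzygy over $R$, so it is free of rank two. Let $e_1\le e_2$ be the degrees of its generators. The cokernel has Hilbert series
\[
\frac{\sum_{i\in\ell}(1-z^{m_i})-(1-z^{e_1})-(1-z^{e_2})}{(1-z)^2}.
\]
This is a polynomial. Expanding at $z=1$, we find
\[
e_1+e_2=m(\ell),\qquad 2\lambda_\ell=e_1^2+e_2^2-\sum_{i\in\ell}m_i^2.
\]
As $e_1^2+e_2^2\ge m(\ell)^2/2$, this proves \eqref{eq:exact}.

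Now let $h$ be the first index on $\ell$. Put $\mu=m_h$, and let $\rho$ and $\sigma$ be the sum and the sum of squares of the other $m_i$ on $\ell$. The covered pairs on $\ell$ contribute $(\rho^2-\sigma)/2$ to \eqref{eq:covered}, so it suffices to show that $2\lambda_\ell\ge(\rho^2-\sigma)/2$.

Take a nonzero element of $V_\ell^*$ that kills $v_h$ and multiply it by $\prod_{i\in\ell\setminus\{h\}}v_i^{m_i}$. The result lies in the kernel, so $e_1\le\rho$. If $\mu\ge\rho$, it follows that $e_1^2+e_2^2\ge\mu^2+\rho^2$ and $2\lambda_\ell\ge\rho^2-\sigma$. If $\mu<\rho$, then $\sigma\le\mu\rho$ gives $\rho^2-\sigma\ge(\rho-\mu)^2$, and
\[
2\lambda_\ell\ge\frac{(\mu+\rho)^2}2-\mu^2-\sigma=\rho^2-\sigma-\frac{(\rho-\mu)^2}2\ge\frac{\rho^2-\sigma}2.\qedhere
\]
\end{proof}

For a real number $B$, let $E_m^B$ be the step of the Harder--Narasimhan filtration that accounts for the exponents at most $B$. Let $W(m,B)\subset V^*\otimes K$ be its generic fibre. The codimension of $W(m,B)$ is the number of exponents greater than $B$. Derivations of $K/k$ act on $V^*\otimes K$ coordinatewise, and we call a $K$-subspace \emph{horizontal} if all of them preserve it.

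\begin{lem}\label{le:derive}
Suppose $0\le m_i'\le m_i-1$ for all $i$. Then $W(m',B)$ contains $W(m,B)$ and the image of $W(m,B)$ under every derivation. If $m_i'=m_i-1$ for all $i$, then also $W(m',B)\subset W(m,B+n)$.
\end{lem}

\begin{proof}
Put $G=E_{m'}/E_{m'}^B$. The slopes of $G$ are less than $-B$, while those of $E_m^B$ are at least $-B$. So the composite $E_m^B\subset E_{m'}\to G$ is zero, and $E_m^B\subset E_{m'}^B$.

Differentiation lowers an order of vanishing by at most one, so the exterior derivative maps $E_m$ into $E_{m'}\otimes\Omega_X$. The induced map $E_m^B\to G\otimes\Omega_X$ is $\OO_X$-linear, by the Leibniz rule and the inclusion just proved. The Euler sequence embeds $G\otimes\Omega_X$ in $G(-1)^{\oplus d}$, whose slopes are less than $-B$. So this map is zero too, which proves the first assertion.

For the second, $E_{m'}^B\otimes\OO_X(-\sum H_i)$ is a subsheaf of $E_m$. It has generic fibre $W(m',B)$, and its slopes are at least $-B-n$. It therefore lies in $E_m^{B+n}$.
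\end{proof}

The characteristic enters in the next lemma.

\begin{lem}\label{le:frob}
Suppose $W=W(m,B)$ is horizontal and has codimension $\kappa\ge1$. Then there is a nonzero homogeneous polynomial map $\pi:V^*\to\bigwedge^\kappa V$, of some degree $D$, with the following properties.
\begin{itemize}
\item The values of $\pi$ are decomposable, and its coordinates are $p$-th powers.
\item The set $Y$ of indices $i$ for which $v_i\wedge\pi$ vanishes on $H_i$ satisfies
\begin{equation}\label{eq:tangent}
m(Y)\ge D+b_{d-\kappa+1}+\dots+b_d.
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Let $\pi$ be the Pl\"ucker vector of the annihilator $W^\perp\subset V\otimes K$, scaled so that its coordinates are homogeneous polynomials with no common factor. Up to sign and order, these are also the Pl\"ucker coordinates of $W$.

Take a basis of $W$ in reduced echelon form. A derivative of a basis vector lies in $W$ and has zeros in all pivot positions, so it is zero. The entries of the basis therefore lie in $K^p$, and so do the ratios of the nonzero coordinates of $\pi$. An irreducible polynomial thus divides these coordinates with multiplicities that are congruent modulo $p$. One of the multiplicities is zero, so every coordinate is a $p$-th power.

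Let $\mathcal W\subset V^*\otimes\OO_X$ be the saturated subsheaf with generic fibre $W$. It has degree $-D$, and $E_m^B=\mathcal W\cap E_m$. At the generic point of $H_i$ it is a subbundle, whose fibre is the annihilator of the $\kappa$-plane given by $\pi$. If $i\notin Y$, that plane does not contain $v_i$. Pairing with $v_i$ then maps $\mathcal W$ onto $\OO_X$ at this point, so $\mathcal W/E_m^B$ has length $m_i$ there. Comparing degrees gives
\[
b_1+\dots+b_{d-\kappa}\ge D+|m|-m(Y).
\]
This is \eqref{eq:tangent}, because the exponents add up to $|m|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hirz}]
Let $V$ be the span of $S$, put $s=\lfloor p/n\rfloor$, and take $m_i=s$ for all $i$. We claim that consecutive exponents differ by at most $n$.

Suppose instead that $b_{j+1}>b_j+n$. Then $W(m,b_j)=W(m,b_j+n)$, so this subspace is horizontal by Lemma~\ref{le:derive}. Apply Lemma~\ref{le:frob}, with $\kappa=d-j$. By \eqref{eq:tangent} we have $D<sn\le p$. Since $p$ divides $D$, the map $\pi$ is constant, and the points indexed by $Y$ lie in a subspace of rank $\kappa$. But the $\kappa$ largest exponents have average greater than $sn/d$, so \eqref{eq:tangent} gives $|Y|>\kappa n/d$. This contradicts the hypothesis, and the claim follows.

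Consequently
\[
\sum_jb_j^2=\frac{s^2n^2}d+\frac1d\sum_{i<j}(b_j-b_i)^2\le\frac{s^2n^2}d+\frac{d^3-d}{12}\,n^2.
\]
On the other hand, \eqref{eq:exact} and the identity $\sum r(r-1)t_r=n(n-1)$ give
\[
\sum_jb_j^2\ge s^2\Bigl(n+\sum_r\bigl(\tfrac12r^2-r\bigr)t_r\Bigr)=\frac{s^2}2\Bigl(n^2+n-\sum_rrt_r\Bigr).
\]
The theorem follows on comparing the two bounds.
\end{proof}

\bigskip

We next allow $n$ to exceed $p$. The following lemma converts a horizontal subspace into a projection that identifies many points.

\begin{lem}\label{le:collapse}
Let $v_1,\dots,v_n$ be distinct points of $\P(V)$, with integer weights $u_1\ge\dots\ge u_n\ge1$. Suppose that
\[
\sum_{i<j\ \mathrm{covered}}u_iu_j\ge\beta|u|
\]
for some $\beta>0$. Then there are an integer $\kappa\ge1$, a set $Y$ of indices with $u(Y)\ge\kappa\beta/2$, and a subspace $Z\subset V$ of dimension at most $\kappa$, such that the points $v_i\notin Z$ with $i\in Y$ have at most
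\[
\frac{6|u|}{\beta p}\,u(Y)
\]
distinct images in $\P(V/Z)$.
\end{lem}

\begin{proof}
The subspace $Z$ will be spanned by some of the $v_i$, so we may enlarge $V$ to ensure that $d\ge3$. The hypothesis implies $\beta\le|u|/2$. Put $t=\lceil2|u|/\beta\rceil$, so that $t\le3|u|/\beta$, and put $B=t\beta$.

For $t<s\le2t$, consider $m=su$ and $W_s=W(su,B)$. The exponents of $m$ have sum $s|u|$. By \eqref{eq:covered}, the sum of their squares is at least $s^2\beta|u|$. So the largest exponent is at least $s\beta>B$, while fewer than $s|u|/B\le t$ exponents exceed $B$. Thus each of the $t$ subspaces
\[
W_{2t}\subset W_{2t-1}\subset\dots\subset W_{t+1}
\]
has codimension between $1$ and $t-1$. It follows that $W_s=W_{s-1}$ for some $s$, and this subspace is horizontal by Lemma~\ref{le:derive}.

Let $\kappa$, $\pi$, $D$ and $Y$ be as in Lemma~\ref{le:frob}, applied to $m=su$. By \eqref{eq:tangent},
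\[
2t\,u(Y)\ge D+\kappa t\beta.
\]
Hence $u(Y)\ge\kappa\beta/2$ and $D\le6|u|\,u(Y)/\beta$.

Among the subspaces $Z$ spanned by points indexed by $Y$, choose a maximal one such that $\pi$ does not vanish identically on $Z^\perp\subset V^*$. The zero subspace qualifies, so such a $Z$ exists. Take $x\in Z^\perp$ with $\pi(x)\ne0$. If $i\in Y$ and $v_i\in Z$, then $x$ lies on $H_i$, so $v_i$ lies in the $\kappa$-plane given by $\pi(x)$. Therefore $\dim Z\le\kappa$.

Some coordinate of $\pi$ restricts on $Z^\perp$ to $P^p$, where $P$ is a nonzero form of degree $D/p$. Suppose $i\in Y$ and $v_i\notin Z$. By maximality, $P$ vanishes on $Z^\perp\cap H_i$, so the linear form $v_i|_{Z^\perp}$ divides $P$. This linear form is the image of $v_i$ in $V/Z$. There are therefore at most $D/p$ distinct images.
\end{proof}

To repeat this step we must allow points to coincide. Let $v_1,\dots,v_n$ now be any list of points of $\P(V)$. A \emph{triple system} is a list of three-element sets of indices, each of which gives three distinct collinear points, such that no pair of indices occurs in more than six members of the list. Given a subspace $U\subset V$, we call an index $i$ \emph{live} if $v_i\notin U$. A triple is live if it contains a live index.

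\begin{lem}\label{le:process}
Fix a triple system and a number $0<\delta\le1$. Let $U_0$ be a subspace with at most $N$ live indices, where $N\ge1$. Then there is a subspace $U\supset U_0$ with
\[
\dim U/U_0\le\frac C\delta\left(1+\frac{\log(1+\delta N)}{\log(2+\delta p)}\right)
\]
for which the number of live triples is at most $\delta N$ times the number of live indices.
\end{lem}

\begin{proof}
Put
\[
\theta=\delta N,\qquad\Lambda=\max\{1,(\delta p/7000)^{1/3}\},\qquad M=(1+\theta)(1+\Lambda).
\]
We start from $U=U_0$ and enlarge $U$ in steps. At each stage, group the live indices into \emph{classes} according to their images in $\P(V/U)$. Let $w(i)$ be the size of the class of $i$, with $w(i)=\infty$ if $i$ is not live. Define
\[
\Psi=\sum_i\log\min\{w(i),M\},
\]
the sum being over the indices that are live for $U_0$. No $w(i)$ decreases when $U$ grows, and $0\le\Psi\le N\log M$.

Suppose that there are $n'$ live indices and more than $\theta n'$ live triples. If some class has size at least $\theta/9$, we add its points to $U$. This raises $\dim U$ by one, and it can happen at most $9/\delta$ times in all.

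Assume then that every class has size less than $\theta/9$. In this situation an index whose $w$-value grows by a factor of at least $1+\Lambda$ adds at least $\log(1+\Lambda)$ to $\Psi$. We shall find an integer $\kappa\ge1$ and an enlargement of $U$, by at most $\kappa$ dimensions, under which this happens for at least $\kappa\theta/576$ indices.

Call a triple \emph{proper} if its indices are live and lie in three different classes. The three images are then collinear. A live triple that is not proper contains two live indices in the same class, so there are fewer than $3n'\cdot\theta/9$ such triples. Hence there are more than $2\theta n'/3$ proper triples. Label each of them $(h,i,j)$ with $w(h)\ge w(i)\ge w(j)$, and call it \emph{balanced} if $w(h)<\Lambda w(j)$.

Suppose first that at least $\theta n'/3$ proper triples are not balanced. They give at least $\theta n'/18$ distinct pairs $(i,j)$, so some $i$ occurs with at least $\theta/18$ different indices $j$. Add $v_i$ to $U$. The class of each such $j$ merges with the class of a corresponding $h$, and $w(j)$ grows by a factor of at least $1+\Lambda$. So we may take $\kappa=1$.

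Otherwise at least $\theta n'/3$ proper triples are balanced. In particular $\Lambda>1$, and so $\delta p=7000\Lambda^3$. Consider the intervals $[\Lambda^e,\Lambda^{e+2})$ for integers $e\ge0$. The three class sizes of a balanced triple lie in a common interval, and each size lies in at most two intervals. So there is an interval $[w_0,\Lambda^2w_0)$ whose classes contain $z\ge1$ indices and at least $\theta z/6$ proper triples.

Regard these classes as distinct points of $\P(V/U)$. Give a class of size $w$ the weight $u=\lceil w/w_0\rceil$, so that $w/w_0\le u\le2w/w_0$, and order the classes by decreasing weight. The two later classes of a proper triple form a covered pair. A pair with weights $u,u'$ arises in this way from at most $6w_0^2uu'$ triples. Since $|u|\le2z/w_0$, we obtain
\[
\sum_{\mathrm{covered}}uu'\ge\frac{\theta z}{36w_0^2}\ge\beta|u|,\qquad\text{where }\beta=\frac\theta{72w_0}.
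\]
Moreover $|u|/\beta\le144z/\theta\le144/\delta$.

Apply Lemma~\ref{le:collapse} in $V/U$, and replace $U$ by the preimage of $Z$. Let $y$ be the number of indices in the classes belonging to $Y$. Then
\[
y\ge\frac{w_0\,u(Y)}2\ge\frac{\kappa\theta}{288}.
\]
Those of them that remain live fall into at most
\[
\frac{864}{\delta p}\,u(Y)\le\frac{1728\,y}{\delta pw_0}<\frac y{4\Lambda^3w_0}
\]
new classes. So at most $y/2$ of them lie in new classes of size less than $2\Lambda^3w_0$. Each of the others previously had $w<\Lambda^2w_0$, so its $w$-value has grown by a factor of at least $2\Lambda\ge1+\Lambda$. There are at least $\kappa\theta/576$ such indices, as required.

Every step enlarges $U$, so the process stops. When it does, $U$ has the required property, and
\[
\dim U/U_0\le\frac9\delta+\frac{576\,N\log M}{\theta\log(1+\Lambda)}=\frac9\delta+\frac{576}\delta\left(1+\frac{\log(1+\theta)}{\log(1+\Lambda)}\right).
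\]
Finally, $\log(1+\Lambda)\ge c\log(2+\delta p)$.
\end{proof}

We construct triple systems as in \cite{BDWY}. A set of size $r\ge3$ carries an idempotent Latin square, that is, a quasigroup operation with $a\circ a=a$. The $r(r-1)$ triples $\{a,b,a\circ b\}$, indexed by the ordered pairs $a\ne b$, have distinct entries. They cover each pair six times and each element $3(r-1)$ times.

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume $n\ge2$. Use the construction above on every special line. This gives a triple system in which every point lies in at least $3\delta(n-1)$ triples. So a subspace with $n'$ live indices has at least $\delta(n-1)n'$ live triples.

Apply Lemma~\ref{le:process} with $U_0=0$, with $N=n$, and with $\delta/3$ in place of $\delta$. Since $\delta(n-1)>\delta n/3$, the resulting subspace $U$ has no live indices. Thus $U$ contains $S$, and the bound on $\dim U$ is the one asserted.
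\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flats}]
Let $V$ be the span of $S$, and put $L=1+\log n/\log(2+p/g)$. Call a subspace $F$ \emph{elementary} if it is spanned by points of $S$ and contains exactly $\dim F$ of them. It suffices to find an elementary subspace of dimension at least $g$.

Put $U_0=0$. For $j\ge1$, let $U_j\supset U_{j-1}$ be a subspace of least dimension containing at least half of the points of $S\setminus U_{j-1}$, and let $r_j=\dim U_j/U_{j-1}$. The $r_j$ add up to $\rank S$. Choose a residue class modulo $5$ on which their sum is at least $\frac15\rank S$.

We start from $F=0$ and treat the indices $j$ in this class with $r_j>0$, in decreasing order. At the start of stage $j$, the subspace $F$ will be elementary and will satisfy $F\cap U_{j+4}=0$. We shall add
\[
g_j=\min\{g,\lceil r_j/(C_1L)\rceil\}
\]
points to $F$, where $C_1$ is a large absolute constant, keeping $F$ elementary and $F\cap U_{j-1}=0$. This proves the theorem with $C=5C_1$.

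Fix $j$, let $F_0$ be the value of $F$ at the start of the stage, and put $N=|S\setminus U_{j-1}|$. Call $a\in S$ \emph{available} if $a\in U_{j+4}$, $a\notin U_{j-1}+F$, and $F+a$ is elementary. Let $A$ be the set of available points. Any of them may be added to $F$.

At most $N/32$ points of $S$ lie outside $U_{j+4}$. A point $a\in S\cap U_{j+4}\setminus U_{j-1}$ is initially unavailable only if $F_0+a$ contains a point $b\ne a$ of $S\setminus F_0$. Since $(F_0+a)\cap U_{j+4}=a$, the point $b$ lies outside $U_{j+4}$, and it determines $a$. So initially $|A|\ge15N/16$. This settles the case $g_j=1$.

Suppose $g_j\ge2$, so that $g_j\le2r_j/(C_1L)$. It is enough to show the following: if $|A|\ge3N/4$ and fewer than $g_j$ points have been added, then we can add a point that makes at most $N/(8g_j)$ points unavailable.

Each point of $A$ is the only point of $S$ with its image in $\P(V/F)$. So if $a$ is added, a point $b\in A$ becomes unavailable only in one of two ways:
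\begin{itemize}
\item[(i)] $a$ and $b$ have the same image in $\P(V/(U_{j-1}+F))$;
\item[(ii)] the line through the images of $a$ and $b$ in $\P(V/F)$ contains a third point of the image of $S\setminus F$.
\end{itemize}
Fewer than $16g_j$ of the images in (i) are shared by more than $N/(16g_j)$ points of $A$. Let $U'$ be spanned by $U_{j-1}+F$ and the points of $A$ with these images.

Form a triple system on $S\setminus F$, viewed in $\P(V/F)$, as follows. On a line with at least three points of $A$, use a Latin square on those points. On a line with exactly two points of $A$ and some further point, take a single triple. Every pair as in (ii) then lies in a triple. Apply Lemma~\ref{le:process} in $V/F$, starting from $U'/F$, with $\delta=1/(400g_j)$. We obtain $U\supset U'$, with at most $\delta N^2$ live triples and with
\[
\dim U\le\dim U_{j-1}+\dim F_0+O(g_jL).
\]

As $U$ contains $F_0$ and $F_0\cap U_{j+4}=0$, the space $(U\cap U_{j+4})/U_{j-1}$ has dimension $O(g_jL)$. This is less than $r_j$ if $C_1$ is large. By the choice of $U_j$, fewer than $N/2$ points of $A$ lie in $U$, and so $|A\setminus U|\ge N/4$. Hence some $a\in A\setminus U$ lies in at most $12\delta N$ triples. For this $a$, at most $24\delta N\le N/(16g_j)$ points satisfy (ii). Since $a\notin U'$, at most $N/(16g_j)$ points satisfy (i). Adding $a$ completes the step.
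\end{proof}

\end{document}
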